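\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\kw}{\mathrm{kw}}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\MGL}{\mathrm{MGL}}
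\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\scomp}{\mathrm{sc}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\uW}{\underline{W}}
\newcommand{\uI}{\underline{I}}
\newcommand{\uKW}{\underline{K}^W}

\title{Convergence of the slice tower over fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Levine's form of Voevodsky's slice convergence conjecture. Over a field of finite virtual $2$-cohomological dimension, the slice filtration on the homotopy of a compact motivic spectrum defines the same topology as the powers of the fundamental ideal, and the slice spectral sequence converges to the completion.
For the sphere spectrum we need no hypothesis on cohomological dimension, and we show that Voevodsky's original conjecture holds precisely over the fields which are not formally real.
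The exponential characteristic is inverted throughout.
Both results come from taking effective covers in the Bachmann--Hopkins resolution of the $\eta$-periodic sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The convergence problem}
Fix a perfect field $k$ of characteristic $\ne 2$, and invert its exponential characteristic $e$.
Voevodsky \cite{Voe} attached to each motivic spectrum $E \in \SH(k)$ its \emph{slice tower}
\[ \dots \to f_{n+1}E \to f_nE \to \dots \to E. \]
The resulting spectral sequence starts from motivic cohomology and is a basic tool for computing motivic stable stems over general fields.
What it can see is governed by the \emph{slice filtration}: for a smooth $k$-scheme $Y$ put
\[ \pi_m(E)_j(Y) = [\Sigma^m\Sigma^\infty_+Y, \Sigma^{j,j}E], \qquad \Fil^n\pi_m(E)_j(Y) = \mathrm{im}\big(\pi_m(f_nE)_j(Y) \to \pi_m(E)_j(Y)\big). \]
Voevodsky conjectured that this filtration is separated for the sphere spectrum $\one$, and more generally for finite spectra \cite[Conjecture 13]{Voe}.
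Following Levine, we read this as a statement about the stalks of the associated sheaves $\upi_m(E)_j$.

Levine proved the conjecture when $k$ has finite cohomological dimension \cite[Theorem 4]{Lev13}.
He also showed that on $\pi_0(\one)_0 = \GW(k)$ the slice filtration is given by the powers of the fundamental ideal $\I$ \cite{Lev11}.
Kriz deduced that the conjecture fails for $\one/3$ over $\R$.
This led to the following correction.

\begin{conjecture*}[{Levine \cite[Conjecture 5]{Lev13}}]
If $k$ has finite virtual cohomological dimension and $E$ is finite, then the slice filtration on each stalk of $\upi_m(E)_j$ becomes separated after completion at $\I$.
\end{conjecture*}

Bachmann--Elmanto--{\O}stv{\ae}r established a derived variant \cite[Theorem 1.1]{BEO}, which gives convergence for spectra such as $E/(2^a,\rho^b)$, where $\rho = [-1]$.
The conjecture itself concerns the homotopy of $E$ before any such reduction, and as far as we know it has remained open.
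Over fields of infinite virtual cohomological dimension, separatedness seems to be unknown even for the sphere, beyond the first few stems.

\subsection{Main results}
Write $\scomp(E) = \lim_n \cof(f_nE \to E)$ for the slice completion, and omit $Y$ from the notation when $Y = \mathrm{Spec}(k)$.

\begin{theorem}[see Theorem \ref{thm:compact}] \label{thm:intro-compact}
Suppose that $\vcd_2(k) < \infty$. Let $E \in \SH(k)$ be compact and $m,j \in \Z$.
\begin{enumerate}
\item Given $a$ and $d$, there exists $n$ such that for all smooth $Y$ of dimension $\le d$,
\[ \Fil^n\pi_m(E)_j(Y) \subset \I^a\cdot\pi_m(E)_j(Y) \quad\text{and}\quad \I^n\cdot\pi_m(E)_j(Y) \subset \Fil^a\pi_m(E)_j(Y). \]
\item The group $\pi_m(\scomp E)_j$ is the $\I$-adic completion of $\pi_m(E)_j$.
\item The group $\bigcap_n\Fil^n\pi_m(E)_j$ is isomorphic to the odd torsion subgroup of $\pi_m(E[\rho^{-1}])_j$.
\end{enumerate}
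\end{theorem}

The bound in (1) depends on $Y$ only through its dimension, so the two filtrations define the same topology on every stalk.
This proves Levine's conjecture with $e$ inverted.
The case not covered by his theorem is that of formally real fields, and there $e=1$.

To state the result for the sphere we need some notation.
Let $\uW \supset \uI^n$ be the sheaves of Witt rings and of powers of the fundamental ideal, with $\uI^n = \uW$ for $n \le 0$.
For $m > 0$ put $O_m = \pi_m^s \otimes \uW[1/2]$, where $\pi_m^s$ is the classical stable stem.
For $i > 0$ put $r = 3+\nu_2(i)$, and define
\begin{equation} \label{eq:Pi}
\Pi_m^n = \begin{cases}
\uI^n & m = 0, \\
O_m \oplus (\uI^n + 2^r\uW)/2^r\uW & m = 4i-1 > 0, \\
O_m \oplus (\uI^n \cap \uW[2^r]) & m = 4i > 0, \\
O_m & \text{other } m > 0.
\end{cases}
\end{equation}
Bachmann and Hopkins \cite[Theorem 8.1]{BH} showed that $\Pi_m := \Pi^0_m$ is the $m$-th homotopy sheaf of $\one[\eta^{-1}]$.

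\begin{theorem}[see Theorem \ref{thm:sphere}] \label{thm:intro-sphere}
Let $k$ be arbitrary, $F/k$ a field extension, and $m \ge 0$.
For large $n$, the group $\Fil^n\upi_m(\one)_j(F)$ injects into $\Pi_m(F)$, and the images form a filtration cofinal with $\Pi_m^\bullet(F)$.
For $m > 0$ we have
\[ \bigcap_n \Fil^n\upi_m(\one)_j(F) \cong \pi_m^s \otimes \W(F)[1/2]. \]
Consequently, Voevodsky's conjecture for the sphere holds over $k$ if and only if $k$ is not formally real.
\end{theorem}

In particular the slice spectral sequence detects every nonzero element of $\upi_m(\one)_j(F)$ that is not odd torsion, over every field.
As an application we determine the kernel and cokernel of $\eta$-completion on all motivic stable stems (Corollary \ref{cor:completion}).
We do not settle Voevodsky's conjecture for general compact spectra over non-real fields of infinite $2$-cohomological dimension; see \S\ref{subsec:open}.

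\begin{remark}
The case $m=0$ of Theorem \ref{thm:intro-sphere} is contained in \cite{Lev11}, and the stems $m = 1,2$ were treated by R\"ondigs--Spitzweck--{\O}stv{\ae}r \cite{RSO1,RSO2}.
The failure over real fields is an easy consequence of Bachmann's description of $\SH(k)[\rho^{-1}]$ \cite{Bac18}; the point of the theorem is that nothing else goes wrong.
The idea of comparing the slices of $\one$ with those of $\one[\eta^{-1}]$ appears in \cite{ORO,OR}.
The relation between the slice tower of Witt theory and the $\I$-adic filtration goes back to R\"ondigs--{\O}stv{\ae}r \cite{RO}.
\end{remark}

\subsection{Proof sketch}
The key input is the fiber sequence of Bachmann--Hopkins
\begin{equation} \label{eq:BH}
\one[\eta^{-1}]_{(2)} \to \kw_{(2)} \xrightarrow{\varphi} \Sigma^4\kw_{(2)},
\end{equation}
in which $\kw$ is connective Witt theory and $\varphi$ is $\psi^3-1$ divided by the Bott element.
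It turns questions about the $\eta$-periodic sphere into questions about multiplication by $9^i-1$ on Witt rings.
We use a filtered form of this principle.

First we show that the connectivity of $f_n(\one/\eta)$ tends to infinity.
Hence, in any fixed range of stems, the tail of the slice tower of $\one$ agrees with that of $\one[\eta^{-1}]$.
By duality, this tail also controls the slice tower of every compact spectrum.

Next we apply $f_n$ to \eqref{eq:BH}.
As pro-objects, the homotopy sheaves of $f_\bullet\kw$ are copies of $\uI^\bullet$, and $\varphi$ acts on them by the integers $9^i-1$.
Theorem \ref{thm:intro-sphere} then follows from two facts about quadratic forms: the ideal $2^r\W(F)$ is $\I$-adically closed, and it has the Artin--Rees property.

Finally, if $\vcd_2(k) < \infty$, then $2 \colon \uI^n \to \uI^{n+1}$ is an isomorphism on any given variety for large $n$.
D\'evissage along \eqref{eq:BH} identifies the homotopy of the slice tower of $E$ with the tower of multiplications by $2$ on the homotopy of $E[\rho^{-1}]$.
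This gives Theorem \ref{thm:intro-compact}.

\subsection{Organization}
Background material is collected in \S\ref{sec:prelim}.
The first two steps above occupy \S\ref{sec:eta} and \S\ref{sec:resolution}; each opens with a summary containing all that is used later.
The main theorems are proved in \S\ref{sec:main}, and \S\ref{sec:applications} gives consequences and describes the case left open.

\subsection{Conventions}
From now on $\SH(k)$ denotes the $\Z[1/e]$-local motivic stable $\infty$-category.
A \emph{tower} $A_\bullet$ is a diagram $\dots \to A_{n+1} \to A_n \to \cdots$, considered for all sufficiently large $n$.
Two descending filtrations are \emph{cofinal} if each term of either contains a term of the other.
We identify the rank zero ideal $\I \subset \GW(k)$ with the fundamental ideal of $\W(k)$.

\subsection{Table of notation}
\begin{center}
\begin{tabular}{lll}
$\vcd_2(k)$ & $2$-cohomological dimension of $k(\sqrt{-1})$ & \\
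$\nu_2$, $A[2^r]$ & $2$-adic valuation, kernel of $2^r$ on $A$ & \\
$\Sm_k^{\le d}$ & smooth $k$-schemes of finite type and dimension $\le d$ & \\
$DE$ & dual of a compact spectrum & \S\ref{subsec:effective} \\
$\Pi_m^\bullet$ & filtration of the $\eta$-periodic stems & \eqref{eq:Pi} \\
$T_\bullet$, $S_\bullet$, $P_\bullet$ & the towers $\Sigma^{n,n}\one$, $f_n\one$, $f_n(\one[\eta^{-1}])$ & \S\ref{sec:eta} \\
$\kw$, $\HW$, $\uKW$ & connective Witt theory, Witt cohomology, Witt $K$-theory & \S\ref{sec:resolution}
\end{tabular}
\end{center}

\section{Preliminaries and Recollections} \label{sec:prelim}

\subsection{Connectivity}
A spectrum $A$ is \emph{$c$-connective} if $\upi_m(A)_* = 0$ for $m < c$.
We use the standard properties of the homotopy $t$-structure recalled in \cite[\S2.4]{BH}.
The $c$-connective spectra are closed under colimits, extensions and $\Sigma^{j,j}$ for $j \in \Z$.
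Connectivities add under smash products, and compact spectra are bounded below.
Since the Nisnevich cohomological dimension of $Y$ is at most $\dim Y$,
\begin{equation} \label{eq:vanishing}
\pi_m(A)_j(Y) = 0 \quad\text{if $A$ is $c$-connective and } m + \dim Y < c.
\end{equation}
The heart is the category of homotopy modules.
Sections of a homotopy module over an irreducible smooth scheme inject into the generic stalk.
Evaluation at a field $F/k$, defined by continuity, is exact, and these functors together detect the vanishing of objects and of maps.

\subsection{Effective covers} \label{subsec:effective}
A spectrum is \emph{$n$-effective} if it lies in the localizing subcategory generated by the $\Sigma^{n,n}\Sigma^\infty_+X$ with $X$ smooth.
The functor $f_n$ is the colocalization onto this subcategory.
It is exact, preserves colimits, and satisfies $f_n\Sigma^{p,q} \simeq \Sigma^{p,q}f_{n-q}$.
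Every compact spectrum is $(-a)$-effective for some $a$, and is dualizable because $e$ is inverted \cite[Appendix B]{LYZ}.

\begin{lemma}[{\cite[Proposition 4]{Bac17}}] \label{lem:right-exact}
The functor $f_n$ preserves $c$-connective spectra.
\end{lemma}

Let $N$ be the fiber of the unit $\one \to \MGL$.

\begin{lemma} \label{lem:MGL}
\begin{enumerate}
\item The spectrum $f_n\MGL$ is $n$-connective.
\item The spectrum $\MGL \wedge N^{\wedge s}$ is a sum of spectra of the form $\Sigma^{2t-s,t}\MGL$.
\item The map $\eta$ lifts to a map $u \colon \Sigma^{1,1}\one \to N$ with $1$-connective cofiber.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the Hopkins--Morel--Hoyois theorem \cite{Hoy} and the proof of \cite[Theorem 4.7]{Spi}, $f_n\MGL$ is a colimit of spectra $\Sigma^{2t,t}\MGL$ with $t \ge n$.

(2) This follows from $\MGL \wedge \MGL \simeq \MGL[b_1,b_2,\dots]$, where $b_t$ has bidegree $(2t,t)$.

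(3) The spectrum $\MGL$ is a colimit of Thom spectra over Grassmannians.
The term indexed by $\mathbb{P}^1$ is $\Sigma^{-2,-1}\Sigma^\infty\mathbb{P}^2 \simeq \one/\eta$, and the later terms add cells $\Sigma^{2t,t}\one$ with $t \ge 2$; see \cite[\S3]{Hoy}.
So $\one/\eta \to \MGL$ has $1$-connective fiber, and this fiber is the cofiber of the induced map $u$.
\end{proof}

\subsection{Inverting $\eta$ and $\rho$}
The following facts are recalled in \cite[\S2.7]{BH}.
We have $\eta\rho = \langle -1\rangle - 1$.
On a spectrum on which $\eta$ or $\rho$ is invertible, $\langle -1\rangle = -1$ and hence $\eta\rho = -2$.
The spectrum $\one^- := \one[1/2,\eta^{-1}]$ is a summand of $\one[1/2]$, and $\rho$ is invertible on it.
By \cite{Bac18}, $\SH(k)[\rho^{-1}]$ is the category of sheaves of spectra on the profinite set of orderings of $k$.

\begin{lemma} \label{lem:real}
Let $E$ be compact and $R = \pi_m(E[\rho^{-1}])_j$.
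Then the $2$-primary torsion of $R$ has bounded order, and $\bigcap_n 2^nR$ is the odd torsion subgroup of $R$.
\end{lemma}
\begin{proof}
The object $E[\rho^{-1}]$ is compact in $\SH(k)[\rho^{-1}]$.
A compact sheaf of spectra on a profinite set is pulled back from a finite quotient, where its stalks are finite spectra.
Thus $R$ is a finite sum of groups $C(U,A)$ of locally constant functions, with $U$ profinite and $A$ finitely generated.
Both claims hold for $A$, and hence for $C(U,A)$.
\end{proof}

\subsection{Witt rings}
Part (2) of the next lemma is a special case of a result of Arason--Elman \cite{AE}.
We include the short deduction from \cite{OVV}.

\begin{lemma} \label{lem:witt}
Let $F$ be a field of characteristic $\ne 2$ and $r \ge 2$.
\begin{enumerate}
\item If $n > \vcd_2(F)$, then $2 \colon \I^n(F) \to \I^{n+1}(F)$ is bijective.
\item For all $n$ we have $\I^{n+r}(F) \cap 2^r\W(F) \subset 2^r\I^n(F)$.
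\item We have $\bigcap_n\I^n(F) = 0$ and $\bigcap_n(\I^n(F) + 2^r\W(F)) = 2^r\W(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first half of (3) is the theorem of Arason--Pfister \cite[Chapter X, \S5]{Lam}.

(1) By the Milnor conjecture and the Arason--Pfister theorem, $\I^n(F(\sqrt{-1})) = 0$.
This implies that $\I^n(F)$ is torsion free and that $\I^{n+1}(F) = 2\I^n(F)$; see \cite[Corollary 35.27]{EKM}.

For the remaining claims we may assume that $2^r \ne 0$ in $\W(F)$.
Then $F$ has characteristic zero, and $2^r$ is the class of the anisotropic Pfister form $\phi = \langle 1,1\rangle^{\otimes r}$.

(2) We may assume that $n \ge 0$ and that $F$ is finitely generated, so that $\vcd_2(F) < \infty$.
Let $x \in \I^{t+r}(F) \cap 2^r\W(F)$ with $t \ge n$.
Then $x$ vanishes over the function field of the norm quadric of the symbol $\{-1,\dots,-1\}$ of length $r$.
By \cite[Theorem 2.1]{OVV}, the kernel of restriction to this field on mod $2$ Milnor $K$-theory is generated by the symbol.
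The Milnor conjecture therefore gives $y \in \I^t(F)$ with $x - 2^ry \in \I^{t+r+1}(F)$.
Starting from $t = n$ and repeating, we reduce to $t > \vcd_2(F)$.
In that case $\I^{t+r}(F) = 2^r\I^t(F)$ by (1).

(3) An element of $\bigcap_n(\I^n(F) + 2^r\W(F))$ maps into $\bigcap_n\I^n(F(\phi)) = 0$.
The kernel of $\W(F) \to \W(F(\phi))$ is $\phi\W(F)$ \cite[Chapter X, \S4]{Lam}.
\end{proof}

\subsection{Towers}
\subsubsection{}
A tower in an abelian category is \emph{pro-zero} if each term receives the zero map from some higher term.
Such towers are closed under subobjects, quotients and extensions.
A map of towers is a \emph{pro-isomorphism} if its kernel and cokernel are pro-zero.

\begin{definition}
A uniformly bounded below tower $A_\bullet$ in $\SH(k)$ is \emph{negligible} if each tower of homotopy modules $\upi_m(A_\bullet)_*$ is pro-zero.
A map of uniformly bounded below towers is a \emph{pro-equivalence} if its cofiber is negligible.
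\end{definition}

\begin{lemma} \label{lem:negligible}
Let $A_\bullet$ be negligible and $Z$ bounded below.
Then for all $m,j,d$, the tower $\pi_m(Z \wedge A_\bullet)_j$ of presheaves on $\Sm_k^{\le d}$ is pro-zero.
\end{lemma}
\begin{proof}
If $A_{n'} \to A_n$ is zero on $\upi_i(-)_*$, then $(A_{n'})_{\ge i} \to (A_n)_{\ge i}$ lifts to $(A_n)_{\ge i+1}$.
Composing finitely many such lifts, we find for any $n$ and $c$ an $n'$ such that $A_{n'} \to A_n$ factors through a $c$-connective spectrum.
Now smash with $Z$ and use \eqref{eq:vanishing}.
\end{proof}

\subsubsection{}
The following notion describes the form in which we shall compute slice towers.

\begin{definition}
Let $G_\bullet$ be a tower in an abelian category with compatible maps to an object $\Pi$, and let $\Pi^\bullet$ be a descending filtration of $\Pi$.
We say that $G_\bullet$ is \emph{modeled on} $\Pi^\bullet$ if the kernels of $G_n \to \Pi$ form a pro-zero tower and the images form a filtration cofinal with $\Pi^\bullet$.
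\end{definition}

Equivalently, $G_\bullet$ and $\Pi^\bullet$ are isomorphic as pro-objects over $\Pi$.
This property is preserved by exact functors.

\begin{lemma} \label{lem:modeled}
Let $E$ be $q$-effective and fix $j$.
Suppose given, for each $m$, a filtered abelian group $\Pi_m^\bullet \subset \Pi_m$ and a map $\pi_m(E)_j \to \Pi_m$ such that $\pi_m(f_\bullet E)_j$ is modeled on $\Pi_m^\bullet$.
Write $\Fil^n = \Fil^n\pi_m(E)_j$.
\begin{enumerate}
\item For large $n$ the map $\Fil^n \to \Pi_m$ is injective, and $\bigcap_n\Fil^n \cong \bigcap_n\Pi_m^n$.
\item We have $\pi_m(\scomp E)_j \cong \lim_n\pi_m(E)_j/\Fil^n$, and there is an exact sequence
\[ 0 \to \bigcap_n\Pi_m^n \to \pi_m(E)_j \to \pi_m(\scomp E)_j \to {\lim_n}^1\,\Pi_m^n \to 0. \]
\item Each term of the slice spectral sequence in weight $j$ is constant from some page on.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $G_n^m = \pi_m(f_nE)_j$, so that $G^m_q = \pi_m(E)_j$.

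(1) For large $n$, the kernel of $G_n^m \to \Pi_m$ maps to zero in $G_q^m$.
This is the injectivity.
Thus $\Fil^\bullet$ and $\Pi_m^\bullet$ are isomorphic pro-groups, and in particular have the same limit.

(2) There are exact sequences
\[ 0 \to \pi_m(E)_j/\Fil^n \to \pi_m(\cof(f_nE \to E))_j \to \ker(G_n^{m-1} \to G_q^{m-1}) \to 0. \]
The right hand tower is pro-zero, and the left hand tower has surjective transition maps.
The Milnor sequence gives the first claim.
The second follows by taking derived limits of $0 \to \Fil^n \to \pi_m(E)_j \to \pi_m(E)_j/\Fil^n \to 0$.

(3) A class on the $n$-th slice survives to page $t$ if and only if its boundary in $G^{m-1}_{n+1}$ lifts to $G^{m-1}_{n+t}$.
Such a lift vanishes in $G^{m-1}_n$, and hence in $\Pi_{m-1}$.
For $t$ large, independently of the class, it then vanishes in $G^{m-1}_{n+1}$, so the class is a permanent cycle.
Incoming differentials originate on the finitely many slices between $q$ and $n$.
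\end{proof}

\section{The slice tower and the Hopf map} \label{sec:eta}

\subsection{Summary}
For $n \ge 0$ put
\[ T_n = \Sigma^{n,n}\one, \qquad S_n = f_n\one, \qquad P_n = f_n(\one[\eta^{-1}]), \]
where the transition maps of $T_\bullet$ are given by $\eta$.
Since $T_n$ is $n$-effective, applying $f_n$ to $T_n \to \one \to \one[\eta^{-1}]$ yields maps of towers $T_\bullet \to S_\bullet \to P_\bullet$.
All terms are $0$-connective, by Lemma \ref{lem:right-exact}.

\begin{theorem} \label{thm:eta}
\begin{enumerate}
\item For $n \ge 0$, the spectrum $f_n(\one/\eta)$ is $\lfloor n/3\rfloor$-connective.
\item The maps $T_\bullet \to S_\bullet \to P_\bullet$ are pro-equivalences.
\item For compact $E$, the towers $f_\bullet E$ and $E \wedge S_\bullet$ are isomorphic as pro-objects over $E$ in the homotopy category.
\end{enumerate}
\end{theorem}

\begin{remark}
Taking limits in (2) recovers the equivalence $\scomp(\one) \simeq \one^\wedge_\eta$ of \cite[Theorem 3.50]{RSO1}.
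We need the statement about towers because the limit does not determine the filtration.
The proof of (1) uses the mechanism by which $\MGL$-nilpotent completion agrees with $\eta$-completion; compare \cite{Man}.
\end{remark}

\subsection{The connectivity estimate}
\begin{proof}[Proof of Theorem \ref{thm:eta}(1)]
Put $U = \one/\eta$ and $c = \lfloor n/3\rfloor$.
By Lemma \ref{lem:right-exact} we may assume that $c \ge 1$.
Write $\iota \colon N \to \one$ for the canonical map.

Let $C$ be the cofiber of $u \wedge u \colon \Sigma^{2,2}\one \to N^{\wedge 2}$.
It is $1$-connective by Lemma \ref{lem:MGL}(3).
The composite of $u \wedge u$ with $\iota^{\wedge 2}$ is $\eta^2$, which acts by zero on $U$.
Hence $\iota^{\wedge 2} \wedge U$ factors as
\[ N^{\wedge 2} \wedge U \to C \wedge U \to U. \]
By iteration, $\iota^{\wedge 2c} \wedge U$ factors through the $c$-connective spectrum $C^{\wedge c} \wedge U$.
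By Lemma \ref{lem:right-exact}, the map
\begin{equation} \label{eq:zero}
\upi_i\big(f_n(N^{\wedge 2c} \wedge U)\big)_* \to \upi_i(f_nU)_*
\end{equation}
is therefore zero for $i < c$.

Let $Q$ be the cofiber of $\iota^{\wedge 2c}$.
It is a finite extension of the spectra $\MGL \wedge N^{\wedge s}$ with $0 \le s < 2c$.
By Lemma \ref{lem:MGL}(1), the spectrum
\[ f_n(\Sigma^{2t-s,t}\MGL) \simeq \Sigma^{2t-s,t}f_{n-t}\MGL \]
is $(n-s)$-connective.
So by Lemma \ref{lem:MGL}(2), $f_nQ$ is $(n-2c+1)$-connective, and likewise $f_{n-1}Q$ is $(n-2c)$-connective.
Thus
\[ f_n(Q \wedge U) \simeq \cof(\Sigma^{1,1}f_{n-1}Q \to f_nQ) \]
is $(n-2c+1)$-connective.
Since $n-2c+1 \ge c$, the map \eqref{eq:zero} is surjective for $i < c$.
Its target therefore vanishes.
\end{proof}

\subsection{Comparison of towers}
\begin{proof}[Proof of Theorem \ref{thm:eta}(2)]
The cofiber of $T_n \to S_n$ is $f_n(\one/\eta^n)$.
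For $n' \ge n$, the transition map from $f_{n'}(\one/\eta^{n'})$ factors through $f_{n'}(\one/\eta^n)$.
This last spectrum is an extension of the $\Sigma^{i,i}f_{n'-i}(\one/\eta)$ with $0 \le i < n$, so it is $\lfloor (n'-n)/3\rfloor$-connective by (1).
Hence the cofiber tower is negligible.

We have $P_n \simeq \mathrm{colim}_{a \ge 0}\, f_n(\Sigma^{-a,-a}\one)$.
The successive cofibers in this sequence are $\Sigma^{-a,-a}f_{n+a}(\one/\eta)$ with $a \ge 1$.
By (1), the cofiber of $S_n \to P_n$ is $\lfloor n/3\rfloor$-connective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eta}(3)]
Choose $a \ge 0$ such that $E$ and $DE$ are $(-a)$-effective.
Then $E \wedge S_n$ is $(n-a)$-effective, so its map to $E$ lifts uniquely to $f_{n-a}E$.

If $B$ is $(n+a)$-effective, then $DE \wedge B$ is $n$-effective, and hence
\[ [B, E \wedge S_n] \cong [DE \wedge B, f_n\one] \cong [DE \wedge B, \one] \cong [B,E]. \]
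In particular $f_{n+a}E \to E$ lifts uniquely to $E \wedge S_n$.
By these two uniqueness statements the lifts commute with the transition maps, and the composites
\[ f_{n+a}E \to E \wedge S_n \to f_{n-a}E, \qquad E \wedge S_{n+2a} \to f_{n+a}E \to E \wedge S_n \]
are transition maps.
\end{proof}

\section{The filtered resolution} \label{sec:resolution}

\subsection{Summary}
Let $\uKW$ be the homotopy module $(\uI^j)_{j \in \Z}$, on which $\eta$ acts by the inclusions $\uI^{j+1} \subset \uI^j$.
Put $K_\bullet = T_\bullet \wedge \uKW$, so that $K_n$ is the homotopy module $\uI^{n+*}$.

\begin{theorem} \label{thm:resolution}
\begin{enumerate}
\item For $m \ge 0$, the tower of homotopy modules $\upi_m(P_\bullet)_*$ is modeled on the filtration $\Pi_m^{\bullet+*}$ of $\upi_m(\one[\eta^{-1}])_*$.
\item Let $Z$ be bounded below with $Z \wedge \one^- \simeq 0$, and fix $j$ and $d$.
If the tower $\pi_m(Z \wedge K_\bullet)_j$ of presheaves on $\Sm_k^{\le d}$ is pro-zero for all $m$, then so is $\pi_m(Z \wedge P_\bullet)_j$.
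\end{enumerate}
\end{theorem}

\subsection{Recollection of the resolution}
Let $\HW$ be the homotopy module $\uW[\eta^{\pm 1}]$, which is the $0$-truncation of $\one[\eta^{-1}]$.
We use the following results.
\begin{enumerate}
\item[(a)] The spectrum $\kw$ is $\eta$-periodic, with $\upi_*(\kw) = \uW[\beta]$ where $|\beta| = 4$, and $\kw/\beta \simeq \HW$ \cite[\S6.3.2]{BH}.
\item[(b)] There is a fiber sequence \eqref{eq:BH}, and on $\upi_{4i}$ the map $\varphi$ is multiplication by $9^i-1$ on $\uW_{(2)}$, for $i > 0$ \cite[Theorem 7.8 and Example 7.5]{BH}.
Here $\nu_2(9^i-1) = 3+\nu_2(i)$ \cite[Lemma 8.2]{BH}.
\item[(c)] For $m > 0$ we have $\upi_m(\one^-) \cong O_m$ \cite[proof of Theorem 8.1]{BH}.
\item[(d)] We have $\upi_0(f_0\HW)_* \cong \uKW$, with its inclusion into $\HW$, and there is a cofiber sequence
\[ \Sigma^{0,-1}\mathrm{H}\Z/2 \to f_0\HW \to \uKW; \]
see \cite[Theorem 17]{Bac17} and \cite[\S6.3.3]{BH}.
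\end{enumerate}
Applying $f_n$ to \eqref{eq:BH} gives a fiber sequence of towers
\begin{equation} \label{eq:filtered}
(P_\bullet)_{(2)} \to f_\bullet\kw_{(2)} \to \Sigma^4f_\bullet\kw_{(2)}.
\end{equation}
Away from $2$ the tower is constant:
\begin{equation} \label{eq:minus}
P_n[1/2] \simeq f_n\one^- \simeq \one^-.
\end{equation}
Indeed $\one^-$ is $0$-effective, being a summand of $\one[1/2]$.
It is then $n$-effective for all $n$, being $\eta$-periodic.

\subsection{The slice tower of Witt theory}
\begin{lemma} \label{lem:HW}
There is a pro-equivalence $f_\bullet\HW \to K_\bullet$ over $\HW$.
\end{lemma}
\begin{proof}
The spectrum $T_n \wedge f_0\HW$ is the $n$-effective cover of $T_n \wedge \HW$, and $\eta^n \colon T_n \wedge \HW \to \HW$ is an equivalence.
Hence $f_\bullet\HW \simeq T_\bullet \wedge f_0\HW$.
By (d), this tower maps to $K_\bullet$ with fiber $T_\bullet \wedge \Sigma^{0,-1}\mathrm{H}\Z/2$.
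The transition maps of the fiber are null, because $\eta$ acts by zero on motivic cohomology.
\end{proof}

\begin{lemma} \label{lem:kw}
If $m = 4i \ge 0$, then $\upi_m(f_\bullet\kw)_*$ is modeled on the filtration $\uI^{\bullet+*}\beta^i$ of $\upi_m(\kw)_*$.
For all other $m$ it is pro-zero.
\end{lemma}
\begin{proof}
The fiber of $f_n\kw \to f_n(\kw/\beta^t)$ is $\Sigma^{4t}f_n\kw$, which is $4t$-connective by Lemma \ref{lem:right-exact}.
So we may replace $\kw$ by $\kw/\beta^t$ for some $t$ with $4t > m$.
This is a finite extension of the spectra $\Sigma^{4a}\HW$ with $0 \le a < t$.
By Lemma \ref{lem:HW}, the tower $\upi_l(f_\bullet\Sigma^{4a}\HW)_*$ is pro-zero for $l \ne 4a$, and is modeled on $\uI^{\bullet+*}$ for $l = 4a$.
No two of the degrees $4a$ are adjacent, so the long exact sequences of pro-objects give the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:resolution}}
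(1) For $m = 0$, Lemma \ref{lem:right-exact} gives $\upi_0(P_n)_* \cong \upi_0(f_n\HW)_*$, and Lemma \ref{lem:HW} applies.

Let $m > 0$.
By \eqref{eq:minus} and (c), inverting $2$ in $\upi_m(P_n)_*$ gives the torsion sheaf $O_m$.
Hence $\upi_m(P_n)_*$ is torsion, and is the direct sum of $O_m$ and its own localization at $2$.
It remains to treat the second summand, using \eqref{eq:filtered}.

By Lemma \ref{lem:kw}, this summand is pro-zero unless $m = 4i$ or $m = 4i-1$ with $i > 0$.
For these $m$ we obtain an exact sequence of pro-objects
\[ 0 \to \upi_{4i}(P_\bullet)_{*,(2)} \to \uI^{\bullet+*}_{(2)} \xrightarrow{\ \varphi\ } \uI^{\bullet+*}_{(2)} \to \upi_{4i-1}(P_\bullet)_{*,(2)} \to 0, \]
which maps to the corresponding exact sequence for \eqref{eq:BH}.
The map from $\uI^{\bullet+*}_{(2)}$ to the constant pro-object $\uW_{(2)}$ is a monomorphism.
By (b), the middle arrow is therefore multiplication by $9^i-1$, which is an odd multiple of $2^r$.

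Its kernel is the tower $\uI^{\bullet+*} \cap \uW[2^r]$, as required for $m = 4i$.
Its cokernel is the tower $\uI^{\bullet+*}/2^r\uI^{\bullet+*}$.
The map $\uI^n/2^r\uI^n \to \uW/2^r\uW$ has image $(\uI^n+2^r\uW)/2^r\uW$ and kernel
\[ (\uI^n \cap 2^r\uW)/2^r\uI^n. \]
By Lemma \ref{lem:witt}(2), the transition map from level $n+r$ to level $n$ is zero on these kernels over every field, and hence is zero.
This proves the claim for $m = 4i-1$.

(2) Call a tower $A_\bullet$ \emph{good} if $\pi_m(Z \wedge A_\bullet)_j$ is pro-zero on $\Sm_k^{\le d}$ for every $m$.
Good towers are closed under shifts, extensions and localization at $2$, and negligible towers are good by Lemma \ref{lem:negligible}.

By assumption $K_\bullet$ is good.
So $f_\bullet\HW$ is good by Lemma \ref{lem:HW}, and hence so is $f_\bullet(\kw/\beta^t)$ for each $t$.
For fixed $m$ and large $t$, Lemma \ref{lem:right-exact} and \eqref{eq:vanishing} show that
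\[ \pi_m(Z \wedge f_n\kw)_j \cong \pi_m(Z \wedge f_n(\kw/\beta^t))_j \]
on $\Sm_k^{\le d}$, for all $n$ at once.
Thus $f_\bullet\kw$ is good, and by \eqref{eq:filtered} so is $(P_\bullet)_{(2)}$.
Finally $Z \wedge P_n[1/2] \simeq 0$ by \eqref{eq:minus}, so that $Z \wedge P_n$ is already $2$-local.
Hence $P_\bullet$ is good. \qed

\section{Main theorems} \label{sec:main}

\subsection{Compact spectra}
\begin{proposition} \label{prop:real}
Suppose that $\vcd_2(k) < \infty$ and that $E$ is compact.
Then for all $m,j,d$, the map
\[ \pi_m(E \wedge T_\bullet)_j \to \pi_m(E[\rho^{-1}] \wedge T_\bullet)_j \]
is a pro-isomorphism of towers of presheaves on $\Sm_k^{\le d}$.
\end{proposition}
\begin{proof}
Let $L$ be the cofiber of $\one \to \one[\rho^{-1}]$ and put $Z = E \wedge L$.
We must show that $\pi_m(Z \wedge T_\bullet)_j$ is pro-zero for all $m$.
The spectrum $Z$ is bounded below, and $Z \wedge \one^- \simeq 0$ because $\rho$ is invertible on $\one^-$.
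By Theorem \ref{thm:eta}(2) and Lemma \ref{lem:negligible}, we may replace $T_\bullet$ by $P_\bullet$.
By Theorem \ref{thm:resolution}(2), it then suffices to treat $K_\bullet$.

We claim that for each compact $B$ there exists $n_0$ such that
\[ [\Sigma^mB \wedge \Sigma^\infty_+Y,\ \Sigma^{n,n}L \wedge \uKW] = 0 \]
for all $n \ge n_0$, all $m$, and all $Y \in \Sm_k^{\le d}$.
The case $B = DE$ completes the proof.

The spectra $B$ with this property form a thick subcategory stable under bigraded suspension.
So we may take $B = \Sigma^\infty_+X$ with $X$ smooth.
The claim then says that the map
\[ H^*(X \times Y, \uI^n) \to \mathrm{colim}_t\, H^*(X \times Y, \uI^{n+t}), \]
with the colimit taken along $\rho$, is an isomorphism.
Since $\eta\rho = -2$ on $\HW$, the map $\rho \colon \uI^n \to \uI^{n+1}$ is multiplication by $-2$.

These cohomology groups are computed by Gersten complexes \cite[Chapter 5]{Mor}, in which a point $x$ of codimension $c$ contributes a copy of $\I^{n-c}(k(x))$.
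We have $\vcd_2(k(x)) \le \vcd_2(k) + \dim X + d - c$.
By Lemma \ref{lem:witt}(1), $\rho$ is therefore an isomorphism of complexes whenever $n > \vcd_2(k) + \dim X + d$.
\end{proof}

\begin{theorem} \label{thm:compact}
Suppose that $\vcd_2(k) < \infty$. Let $E$ be compact and $m,j \in \Z$.
\begin{enumerate}
\item Given $a \ge 0$ and $d$, there exists $n$ such that on $\Sm_k^{\le d}$,
\[ \Fil^n\pi_m(E)_j \subset (1-\langle -1\rangle)^a\,\pi_m(E)_j \quad\text{and}\quad \I^n\cdot\pi_m(E)_j \subset \Fil^a\pi_m(E)_j. \]
\item The tower of groups $\pi_m(f_\bullet E)_j$ is modeled on the filtration $2^\bullet R$ of $R = \pi_m(E[\rho^{-1}])_j$.
\item We have $\pi_m(\scomp E)_j \cong (\pi_m(E)_j)^\wedge_\I$, and $\bigcap_n\Fil^n\pi_m(E)_j$ is isomorphic to the odd torsion subgroup of $R$.
Each term of the slice spectral sequence is constant from some page on.
\end{enumerate}
\end{theorem}
\begin{proof}
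Choose $q$ such that $E$ is $q$-effective.
Consider the presheaves $G_n = \pi_m(f_nE)_j$ and $\mathcal{R} = \pi_m(E[\rho^{-1}])_j$ on $\Sm_k^{\le d}$.
Theorem \ref{thm:eta}(2,3), Lemma \ref{lem:negligible} and Proposition \ref{prop:real} give $\GW(k)$-linear isomorphisms of pro-objects over $\mathcal{R}$,
\[ G_\bullet \cong \pi_m(E \wedge S_\bullet)_j \cong \pi_m(E \wedge T_\bullet)_j \cong \pi_m(E[\rho^{-1}] \wedge T_\bullet)_j. \]
Use $\rho^n$ to identify the $n$-th term on the right with $\mathcal{R}$.
The transition map becomes $\eta\rho = -2$, so that
\begin{equation} \label{eq:two-adic}
G_\bullet \cong \big(\dots \xrightarrow{-2} \mathcal{R} \xrightarrow{-2} \mathcal{R} \xrightarrow{-2} \mathcal{R}\big).
\end{equation}

(1) The element $1-\langle -1\rangle \in \I$ acts on $\mathcal{R}$ as $2$, and so is an automorphism of the pro-object \eqref{eq:two-adic}.
Hence the cokernel of $(1-\langle -1\rangle)^a$ on $G_\bullet$ is pro-zero.
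For large $n$, the image of $G_n$ in $G_q = \pi_m(E)_j$ therefore lies in $(1-\langle -1\rangle)^aG_q$.
This is the first inclusion.

The ideal $\I$ is generated by the elements $\langle x\rangle - 1 = \eta[x]$ with $x \in k^\times$.
So every element of $\I^n\cdot\pi_m(E)_j$ is in the image of $\eta^n \colon \Sigma^{n,n}E \to E$.
The source of this map is $(n+q)$-effective, which gives the second inclusion for $n \ge a-q$.

(2) Evaluate \eqref{eq:two-adic} at $\mathrm{Spec}(k)$.
The $n$-th term maps to $R$ by $(-2)^n$, with image $2^nR$ and kernel $R[2^n]$.
The kernels form a pro-zero tower because the $2$-primary torsion of $R$ is bounded (Lemma \ref{lem:real}).

(3) Combine (1) and (2) with Lemmas \ref{lem:modeled} and \ref{lem:real}.
\end{proof}

\subsection{The sphere}
\begin{theorem} \label{thm:sphere}
Let $F/k$ be a field extension, $m \ge 0$ and $j \in \Z$.
\begin{enumerate}
\item The tower $\upi_m(f_\bullet\one)_j(F)$ is modeled on $\Pi_m^\bullet(F)$.
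There exists $n_0$, independent of $j$ and $F$, such that $\Fil^{n_0}\upi_m(\one)_j(F)$ injects into $\Pi_m(F)$.
\item The group $\bigcap_n\Fil^n\upi_m(\one)_j(F)$ is zero for $m = 0$, and is isomorphic to $\pi_m^s \otimes \W(F)[1/2]$ for $m > 0$.
\item The slice filtration is separated on all stalks of all the sheaves $\upi_m(\one)_j$ if and only if $k$ is not formally real.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Theorems \ref{thm:eta}(2) and \ref{thm:resolution}(1), the tower of homotopy modules $\upi_m(S_\bullet)_*$ is modeled on $\Pi_m^{\bullet+*}$.
In particular there exists $n_0$ such that the kernel of $\upi_m(S_{n_0})_* \to \upi_m(\one[\eta^{-1}])_*$ maps to zero in $\upi_m(S_0)_* = \upi_m(\one)_*$.
Now evaluate at $F$ in weight $j$.

(2) By (1), the intersection is isomorphic to $\bigcap_n\Pi_m^n(F)$.
In \eqref{eq:Pi}, the summands other than $O_m$ have zero intersection by Lemma \ref{lem:witt}(3).

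(3) If $k$ is not formally real, then $\W(F)[1/2] = 0$ for every $F/k$.
So the filtration is separated at generic points, by (2).
Every stalk injects into its sections over the fraction field, compatibly with the filtrations, so it is separated everywhere.
If $k$ is formally real, then $\pi_3^s \otimes \W(k)[1/2] = \W(k)/3$, which is nonzero because it has a signature map onto $\Z/3$.
\end{proof}

\begin{remark}
The definition of convergence in \cite{Voe,Lev13} also refers to the filtration on the homotopy of each $f_qE$.
The slice towers of $E$ and $f_qE$ agree from level $q$ on, so the proofs above apply without change to $f_qE$ and $f_q\one$.
\end{remark}

\section{Applications} \label{sec:applications}

\subsection{Finiteness of the filtration}
Levine's theorem assumes finite cohomological dimension at all primes.
Only the prime $2$ matters.

\begin{corollary}
Suppose that $k$ has finite $2$-cohomological dimension and that $E$ is compact.
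Given $m,j,d$, there exists $n$ such that $\Fil^n\pi_m(E)_j(Y) = 0$ for all $Y \in \Sm_k^{\le d}$.
\end{corollary}
\begin{proof}
The field $k$ has no orderings, so $E[\rho^{-1}] \simeq 0$ and the tower \eqref{eq:two-adic} is pro-zero.
\end{proof}

\subsection{Stems of the $\eta$-complete sphere}
Slice computations produce the homotopy of $\scomp(\one) \simeq \one^\wedge_\eta$.
We can now say exactly how this differs from the homotopy of $\one$.

\begin{corollary} \label{cor:completion}
For any $k$ and $m > 0$ there is an exact sequence
\[ 0 \to \pi_m^s \otimes \W(k)[1/2] \to \pi_m(\one)_j \to \pi_m(\one^\wedge_\eta)_j \to {\lim_n}^1\,\Pi_m^n(k) \to 0. \]
The last group vanishes if $m \equiv 1,2 \pmod 4$, or if $\vcd_2(k) < \infty$.
\end{corollary}
\begin{proof}
The sequence comes from Theorem \ref{thm:sphere} and Lemma \ref{lem:modeled}(2).
In the two special cases the tower $\Pi_m^\bullet(k)$ is eventually constant: by definition in the first, and by Lemma \ref{lem:witt}(1) in the second.
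\end{proof}

\begin{example}
Let $k = \overline{\Q}(t_1,t_2,\dots)$ and let $m > 0$ be congruent to $0$ or $3$ modulo $4$.
Then $2 = 0$ in $\W(k)$, so $\Pi_m^n(k) = \I^n(k)$ and the sequence reads
\[ 0 \to \pi_m(\one)_j \to \pi_m(\one^\wedge_\eta)_j \to \W(k)^\wedge_\I/\W(k) \to 0. \]
The ring $\W(k)$ is countable, while its completion is not, since every $\I^n/\I^{n+1}$ is nonzero.
So over this field the slice filtration is separated but not complete.
\end{example}

\subsection{The role of the characteristic}
We inverted $e$ in order to have Lemma \ref{lem:MGL}(1) and the dualizability of compact spectra.
The recent preprint \cite{BH26} establishes the Hopkins--Morel isomorphism at the characteristic.
With this input Lemma \ref{lem:MGL}(1) holds integrally, and then so do all our results in odd characteristic, provided that $E$ is assumed dualizable.

The arguments of \S\ref{sec:eta} also apply in characteristic $2$, with $2$ inverted.
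There $\eta = 0$, so Theorem \ref{thm:eta} shows that the slice filtration of a compact spectrum is finite on each $\Sm_k^{\le d}$.
We make no claim about the $2$-primary part in characteristic $2$.

\subsection{The remaining case} \label{subsec:open}
Let $k$ be non-real of infinite $2$-cohomological dimension.
We have proved Voevodsky's conjecture over $k$ for the sphere, but not for all compact spectra.
The general case contains a question about quadratic forms.
Let $J \subset \I$ be the ideal generated by elements $x_1,\dots,x_t$, and let $E$ be the cofiber of $(x_1,\dots,x_t) \colon \one^{\oplus t} \to \one$.
By Lemma \ref{lem:right-exact} and \cite{Lev11}, the slice filtration on $\pi_0(E)_0 = \GW(k)/J$ is the $\I$-adic one.
The conjecture for these $E$ would thus imply that every finitely generated ideal contained in $\I$ is $\I$-adically closed, and we do not know whether this is true.
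For the sphere, the resolution \eqref{eq:BH} reduces the problem to the ideals $2^r\W(k)$, which are generated by Pfister forms and so are closed.

\end{document}
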